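\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\s{\mathfrak{s}}
\def\z{\mathfrak{z}}
\def\fa{\mathfrak{a}}
\def\m{\mathfrak{m}}
\def\id{\mathrm{id}}
\def\ad{\operatorname{ad}}
\def\Aut{\operatorname{Aut}}

\title{Endomorphisms of $\mathbb{P}^k$ with the same Green measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Levin and Przytycki described the pairs of rational maps of $\P^1$ which have the same measure of maximal entropy. We prove the corresponding theorem for endomorphisms of $\P^k$ in every dimension. Either two iterates $F$ and $G$ satisfy $F\circ G=F\circ F$ and $G\circ F=G\circ G$, or both maps lift to a finite cover on which they normalize the action of a semi-abelian variety.

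With the same exception, we characterize the pairs defined over a number field whose common preperiodic points are Zariski dense, and we show that commuting endomorphisms share an iterate, with no assumption on their degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an endomorphism of $\P^k=\P^k(\C)$ of degree $d\geq2$. Let $T_f$ be its Green current, $\mu_f=T_f^k$ its Green measure and $J_f$ the support of $\mu_f$. When $f$ is defined over a number field, the Galois orbits of a generic sequence of preperiodic points equidistribute toward $\mu_f$, by a theorem of Yuan \cite{Yuan}. Gauthier and Vigny \cite{GV} obtained such a statement for the periodic points of a class of birational maps of $\P^k$. These results show that two maps with many periodic points in common have the same Green measure. To reach an algebraic conclusion, one still has to answer the following question: \emph{when do two maps have the same Green measure?}

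For $k=1$, the answer is due to Levin \cite{Levin} and to Levin and Przytycki \cite{LP}. Unless $f$ is a power, Chebyshev or Latt\`es map, the equality $\mu_f=\mu_g$ holds if and only if there are iterates $F=f^n$ and $G=g^m$, with $n,m\geq1$, such that
\begin{equation}\label{rel}
F\circ G=F\circ F\quad\text{and}\quad G\circ F=G\circ G.\tag{$\star$}
\end{equation}
For polynomial automorphisms, rigidity theorems in the same spirit were proved by Dujardin and Favre \cite{DF}, Abboud \cite{Abboud} and Vigny \cite{Vigny}.

For endomorphisms of $\P^k$ with $k\geq2$, the results we know of deal with particular cases. Commuting maps have the same Green measure. Dinh and Sibony \cite{DS-commute} classified them when their degrees are multiplicatively independent, and Ji, Song and Xie \cite{JSX} extended this to polarized endomorphisms. Kaufmann \cite{Kaufmann} treated the remaining degrees on $\P^2$. Y.~Zhang studied measure rigidity for regular polynomial endomorphisms \cite{Zhang1} and the centralizer of a general endomorphism \cite{Zhang2}.

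\medskip

Here we answer the question for all endomorphisms of $\P^k$. The exceptional maps of dimension one are replaced by the following class. A \emph{semi-abelian model} of $f$ consists of a finite surjective morphism $\pi:Y\to\P^k$, with $Y$ a normal variety, and of a semi-abelian variety $A\subset\Aut(Y)$ of positive dimension, for which there are an endomorphism $f_Y$ of $Y$ and an isogeny $\alpha$ of $A$ such that
\begin{equation}\label{model}
\pi\circ f_Y=f\circ\pi\quad\text{and}\quad f_Y(a\cdot y)=\alpha(a)\cdot f_Y(y)\quad\text{for all }a\in A,\ y\in Y.\tag{$\dag$}
\end{equation}
If such a model exists, we say that $f$ is \emph{of semi-abelian type}. For $k=1$, these are exactly the power, Chebyshev and Latt\`es maps. For $k\geq2$, the group $A$ need not have an open orbit, and this cannot be avoided (see \S\ref{sec:examples}).

\begin{Theorem}\label{tm:A}
Let $f$ and $g$ be endomorphisms of $\P^k$ of degrees at least $2$ with $\mu_f=\mu_g$. Then either $f$ and $g$ have iterates satisfying \eqref{rel}, or they have a common semi-abelian model.
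\end{Theorem}

Conversely, \eqref{rel} always implies $\mu_f=\mu_g$.

We turn to the arithmetic problem. Baker and DeMarco \cite{BDM} for $k=1$, and Yuan and Zhang \cite{YZ} in general, proved that two endomorphisms with a Zariski dense set of common preperiodic points have the same preperiodic points. Theorem~\ref{tm:A} identifies the relation behind this coincidence. It also gives a version of Ritt's theorem on commuting maps in every dimension. We write $\widehat h_f$ for the canonical height of $f$. A sequence of points is \emph{generic} if every proper subvariety contains only finitely many of its terms.

\begin{Theorem}\label{tm:B}
Let $f$ and $g$ be endomorphisms of $\P^k$ of degrees at least $2$, and assume that $f$ is not of semi-abelian type.
\begin{enumerate}
\item If $f$ and $g$ are defined over a number field, the following are equivalent:
\begin{enumerate}
\item there is a generic sequence $(x_i)$ in $\P^k(\bar{\mathbb{Q}})$ with $\widehat h_f(x_i)+\widehat h_g(x_i)\to0$;
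\item the common preperiodic points of $f$ and $g$ are Zariski dense;
\item $f$ and $g$ have the same preperiodic points;
\item $f$ and $g$ have iterates satisfying \eqref{rel}.
\end{enumerate}
\item If $f$ and $g$ commute, then $f^n=g^m$ for some $n,m\geq1$.
\end{enumerate}
\end{Theorem}

The method is local, and it also extends to all dimensions the algebraicity of local isomorphisms studied for $k=1$ by Dujardin, Favre and Gauthier \cite{DFG} and by Ji and Xie \cite{JX}.

\begin{Theorem}\label{tm:C}
Let $f$ and $g$ be as in Theorem~\ref{tm:B}. Let $V\subset\P^k$ be a connected open set meeting $J_f$, and let $\sigma:V\to\P^k$ be a holomorphic map with $\sigma^*T_g=c\,T_f$ for some $c>0$. Then the Zariski closure of the graph of $\sigma$ has dimension $k$. It is preperiodic under $f^n\times g^m$ for some $n,m\geq1$ such that $\deg f^n=\deg g^m$.
\end{Theorem}

As in \cite{Levin,LP}, the relation \eqref{rel} comes from a normal family of local symmetries of $T_f$, provided these symmetries are isolated. The difficulty is to understand what happens when they are not. Following Dinh and Sibony \cite{DS-commute} and Berteloot and Loeb \cite{BL}, we pull the current back by a Poincar\'e map. In those papers the symmetries are numerous enough to make the situation homogeneous. Here they may move in a few directions only, and a priori they form an infinite dimensional family.

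We first show that, at a well chosen periodic point, the symmetries close to the identity belong to a Lie group acting on the whole Poincar\'e domain. We then prove that the Poincar\'e map is periodic under a lattice, and we deduce that some of the vector fields preserving $T_f$ are algebraic. For this last point we use Siu's theorem, an idea taken from \cite{DFG}. These vector fields generate the group $A$.

Continuity of the potentials and repelling periodic points are used throughout, so the proofs do not apply to the birational maps of \cite{GV}.

\section{Preliminaries}

\subsection{Green currents and inverse branches}
We refer to \cite{DS-survey} for this paragraph. We often write $T$, $\mu$ and $J$ for $T_f$, $\mu_f$ and $J_f$. They are unchanged when $f$ is replaced by an iterate.

The current $T$ is the only positive closed $(1,1)$-current of mass $1$ with continuous potentials such that $f^*T=dT$. Its pull-back to $\C^{k+1}\setminus\{0\}$ is $dd^c\mathcal{G}_f$, where $\mathcal{G}_f-\log\|\cdot\|$ is a continuous function on $\P^k$. By uniqueness for the Monge--Amp\`ere equation \cite{Blocki}, $\mu_f=\mu_g$ if and only if $T_f=T_g$.

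The measure $\mu$ is mixing and gives no mass to pluripolar sets, and $J$ is totally invariant. In particular, if a connected open set $V$ meets $J$, a holomorphic function on $V$ which vanishes on $V\cap J$ is zero. By Briend and Duval \cite{BD}, the repelling periodic points lying in $J$ are dense in $J$. In the sequel, \emph{repelling point} always means such a point.

We also need the estimate from which \cite{BD} derives this density. It follows from mixing and from the exponential contraction of typical inverse branches.
\begin{quote}
(BD) If an open set $U$ meets $J$, there are a ball $U_0\Subset U$ meeting $J$ and $\epsilon_0>0$ such that, for all large $n$, the map $f^n$ has at least $\epsilon_0d^{kn}$ inverse branches $\tau:U_0\to U_0$.
\end{quote}

\subsection{Normal families and algebraicity}
Let $g$ be another endomorphism of degree at least $2$. The next lemma uses the lifting argument of Ueda \cite{Ueda}.

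\begin{lemma}\label{lm:normal}
Let $V$ be a connected complex manifold.
\begin{enumerate}
\item Let $\psi_j:V\to\P^k$ be holomorphic maps with $\psi_j^*T_g=dd^cu_j$, where the $u_j$ are continuous and converge locally uniformly to $u$. Then a subsequence converges to a map $\psi$ with $\psi^*T_g=dd^cu$.
\item If $\psi^*T_g=0$ and $\psi(V)$ contains a repelling point of $g$, then $\psi$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
On a small ball, lift $\psi_j$ to a map $\hat\psi_j$ with values in $\C^{k+1}\setminus\{0\}$. The function $\mathcal{G}_g\circ\hat\psi_j-u_j$ is pluriharmonic, so we can choose the lift so that it vanishes. Then $\|\hat\psi_j\|$ is locally bounded above and away from $0$, and Montel's theorem gives (1).

In (2), the family $(g^n\circ\psi)_n$ is normal by (1). If $\psi$ were not constant, its first non-zero jet at a preimage of the repelling point would be expanded without bound.
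\end{proof}

\begin{lemma}\label{lm:siu}
Let $U_0\Subset U$ be as in \emph{(BD)}, and let $c,\epsilon>0$. Let $\psi_n:U\to\P^k$ be holomorphic maps with $\psi_n^*T_g=c_nd^nT$ and $c_n\leq c$. Let $\psi:U_0\to\P^k$ be such that, for infinitely many $n$, the equality $\psi_n\circ\tau=\psi$ holds for at least $\epsilon d^{kn}$ inverse branches $\tau:U_0\to U_0$ of $f^n$. Then the Zariski closure of the graph of $\psi$ has dimension $k$, and its degree is bounded in terms of $f,g,U,U_0,c$ and $\epsilon$ only.
\end{lemma}

\begin{proof}
Put $h_n=(f^n,\psi_n)$, and let $\omega$ be the sum of the Fubini--Study forms on $\P^k\times\P^k$. It differs from the sum of $T$ and $T_g$ by the $dd^c$ of a bounded function. Hence the forms $d^{-n}h_n^*\omega$ have uniformly bounded local potentials.

Fix a cut-off function $\chi\geq0$ on $U$ equal to $1$ on $U_0$. By the Chern--Levine--Nirenberg inequality, the mass of $h_n^*\omega^j$ on the support of $\chi$ is $O(d^{jn})$. So the positive currents
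\[\langle R_n,\phi\rangle:=d^{-kn}\int\chi\,h_n^*\phi\]
have bounded mass. For a test form $\phi$ of degree $2k-1$, the Cauchy--Schwarz inequality gives
\[|\langle dR_n,\phi\rangle|\leq Cd^{-kn}\Big(\int d\chi\wedge d^c\chi\wedge h_n^*\omega^{k-1}\Big)^{1/2}\Big(\int_{\operatorname{supp}\chi}h_n^*\omega^k\Big)^{1/2}=O(d^{-n/2}).\]
Let $R$ be a limit value of $R_n$ along the integers $n$ of the statement. It is a positive closed current of bidimension $(k,k)$.

The sets $\tau(U_0)$ are disjoint, and $h_n\circ\tau=(\id,\psi)$ for the branches of the statement. Thus the Lelong number of $R$ is at least $\epsilon$ along the graph of $\psi$. By Siu's theorem \cite{Siu}, this graph lies in an irreducible subvariety $Z$ of dimension $k$ with $R\geq\epsilon[Z]$. The bound on the mass of $R$ bounds the degree of $Z$.
\end{proof}

\subsection{Poincar\'e maps and weights}\label{sec:poincare}
Let $o$ be a repelling point. Whenever we work at $o$, we replace $f$ by an iterate which fixes it. Let $\lambda_1,\ldots,\lambda_k$ be the multipliers at $o$. Put $a_j=\log|\lambda_j|>0$ and $D=\operatorname{diag}(e^{a_1},\ldots,e^{a_k})$. A monomial $z^\beta$ in the $j$-th component of a map, or of a vector field, is given the \emph{weight} $\langle\beta,a\rangle-a_j$. Below any given bound there are only finitely many such monomials, and weights add under the Lie bracket.

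By the Poincar\'e--Dulac theorem, there are a holomorphic map $\Phi:\C^k\to\P^k$ and a polynomial automorphism $\Lambda$ of $\C^k$ such that
\[f\circ\Phi=\Phi\circ\Lambda,\qquad\Phi(0)=o.\]
The map $\Phi$ is invertible near $0$, all the terms of $\Lambda$ have weight $0$, and $\Lambda^{-m}\to0$ locally uniformly. We identify a small neighborhood of $0$ with its image by $\Phi$. The following elementary facts will be used often.
\begin{itemize}
\item[(W1)] We have $\Lambda=D\Lambda_0=\Lambda_0D$, where the maps $\Lambda_0^{\pm m}$ have bounded degree and their coefficients grow at most polynomially with $m$. The substitution $\sigma\mapsto D^m\sigma D^{-m}$ multiplies the terms of weight $w$ by $e^{-mw}$. On the vector fields of weight $w$, the eigenvalues of $\Lambda_*$ have modulus $e^{-w}$.
\item[(W2)] A vector field whose terms have weight $\leq0$ is complete, since it preserves the finite dimensional space of polynomials of weighted degree $\leq\max a_j$. The fields whose terms have negative weight form the Lie algebra of a unipotent algebraic group of polynomial automorphisms.
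\end{itemize}
We set $\Theta=\Phi^*T$ and $\tilde J=\Phi^{-1}(J)$. Then $\Lambda^*\Theta=d\,\Theta$ and $\Lambda(\tilde J)=\tilde J$, and $\Theta=dd^cu$ for a continuous function $u$ on $\C^k$.

\subsection{Two results from Lie theory}
The first one says that the Tanaka prolongation of a sub-Riemannian symbol is trivial.

\begin{theorem}[Morimoto \cite{Morimoto}]\label{tm:morimoto}
Let $\m=\m_{-1}\oplus\cdots\oplus\m_{-l}$ be a finite dimensional graded real Lie algebra generated by $\m_{-1}$. Fix a scalar product on $\m_{-1}$, and let $\m_0$ be the algebra of graded derivations of $\m$ which are skew-symmetric on $\m_{-1}$. Then any linear map $b:\m\to\m\oplus\m_0$ of degree $+1$ such that $b[x,y]=[bx,y]+[x,by]$ is zero.
\end{theorem}

\begin{theorem}[Auslander \cite{Auslander}]\label{tm:auslander}
Let $N$ be a simply connected nilpotent Lie group and $H$ a compact group of automorphisms of $N$. If $\Gamma$ is a discrete cocompact subgroup of $N\rtimes H$, then $\Gamma\cap N$ is a cocompact lattice in $N$.
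\end{theorem}

A lattice in $N$ meets the center of $N$ in a lattice of the center \cite[Chapter~II]{Raghunathan}.

\section{Local symmetries of the Green current}

A \emph{symmetry} is a biholomorphism between open sets which preserves $T$, or $\Theta$ when we work in $\C^k$. We denote by $\g(x)$ the real Lie algebra of germs at $x$ of holomorphic vector fields whose real flow consists of symmetries. In other words, the Lie derivative of the current along the field vanishes. This condition is preserved under locally uniform limits.

\subsection{Global symmetries}
Fix a repelling point $o$ and keep the notation of \S\ref{sec:poincare}. Let
\[S=\{\sigma\in\Aut(\C^k)\,:\ \sigma^*\Theta=\Theta\},\]
and let $H\subset S$ be the stabilizer of $0$. Both groups are normalized by $\Lambda$.

\begin{lemma}\label{lm:proper}
Let $\sigma_j:V_j\to V_j'$ be symmetries of $\Theta$, such that each compact subset of $\C^k$ lies in $V_j\cap V_j'$ for $j$ large. Assume that there is a bounded sequence $(z_j)$ such that $(\sigma_j(z_j))$ is bounded. Then a subsequence of $(\sigma_j)$ converges to an element of $S$.
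\end{lemma}

\begin{proof}
The assumptions are the same for the maps $\sigma_j^{-1}$. It is thus enough to show that $(\sigma_j)$ is uniformly bounded on every closed ball $B$ containing the points $z_j$.

Suppose it is not. Let $U$ be a small ball around $0$, so that $\Phi$ is injective on $\overline U$. Along a subsequence, there are integers $m_j\to\infty$ with $\Lambda^{-m_j}\sigma_j(B)\not\subset U$. The maps $\psi_j=\Phi\Lambda^{-m_j}\sigma_j$ satisfy $\psi_j^*T=d^{-m_j}\Theta$ and $\psi_j(z_j)\to o$. By Lemma~\ref{lm:normal}, they converge to the constant $o$ uniformly on $B$. But the connected set $\Lambda^{-m_j}\sigma_j(B)$ meets $\partial U$, which is a contradiction.
\end{proof}

So $S$ is locally compact and acts properly on $\C^k$. By the theorem of Bochner and Montgomery \cite{BM}, it is a Lie group. Its Lie algebra $\s$ consists of the complete holomorphic vector fields preserving $\Theta$. The group $H$ is compact, so it embeds in $\mathrm{GL}_k(\C)$ through the derivative at $0$.

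Write $\g=\g(0)$. Let $\g_w$ be the space of elements of $\g$ of pure weight $w$, and put $\n=\bigoplus_{w<0}\g_w$. By (W2), $N=\exp\n$ is a closed, simply connected, nilpotent group of automorphisms of $\C^k$.

\begin{proposition}\label{prop:graded}
The component of weight $w$ of an element of $\g$ belongs to $\g_w$ and preserves $\Theta$ on all of $\C^k$. We have $\s=\n\oplus\g_0$, and $\g_0$ is the Lie algebra of $H$. The group $N\subset S$ acts freely, and $S\cdot0=N\cdot0$.
\end{proposition}

\begin{proof}
Consider the elements of $\g$ with no term of weight $<w$, and let $E_w$ be the space of their components of weight $w$. It is finite dimensional and invariant under $\Lambda_*$. Choose a linear map $\ell:E_w\to\g$ such that $\ell(\xi)-\xi$ has only terms of weight $>w$. By (W1), for $\xi\in E_w$ we have
\[\Lambda_*^m\,\ell(\Lambda_*^{-m}\xi)\longrightarrow\xi\]
locally uniformly on $\C^k$. Hence $\xi$ preserves $\Theta$ everywhere. The first assertion follows by induction on $w$. Together with (W2), it gives $\n\oplus\g_0\subset\s$.

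On the Lie algebra of $H$, the map $\Lambda_*$ preserves the quadratic form $\xi\mapsto-\operatorname{tr}(d\xi(0)^2)$, which is positive definite. Its eigenvalues there have modulus $1$, so this Lie algebra is contained in $\g_0$. If $\xi\in\s$, its part of weight $\geq0$ lies in $\s$ and vanishes at $0$, so it belongs to the Lie algebra of $H$. This gives the second assertion.

The stabilizers in $N$ are compact, hence trivial. The orbit $N\cdot0$ is the orbit of the identity component $S^\circ$, so it is open in $S\cdot0$. For $\sigma\in S$, the points $\Lambda^{-m}\sigma(0)=\Lambda^{-m}\sigma\Lambda^m(0)$ lie in $S\cdot0$ and tend to $0$. They eventually lie in $N\cdot0$. As this orbit is $\Lambda$-invariant, $\sigma(0)\in N\cdot0$.
\end{proof}

\subsection{Infinitesimal symmetries at a regular point}
For $x\in J$, let $r(x)$ be the dimension of the complex span of $\{\xi(x):\xi\in\g(x)\}$.

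\begin{definition}
The \emph{rank} of $T$ is $r=\max_{x\in J}r(x)$. A repelling point $o$ is \emph{regular} if $r(o)=r$.
\end{definition}

The set $\{r(x)=r\}$ is open in $J$, so regular points exist and are dense in it.

\begin{proposition}\label{prop:finite}
If $o$ is regular, then $\g=\s$, and the identity component $H^\circ$ acts faithfully on $N$ by conjugation. In particular $\dim\g\leq k^2+2k$, and $\g=0$ when $r=0$.
\end{proposition}

\begin{proof}
Let $N_\C$ be the unipotent group with Lie algebra $\n_\C:=\n+i\n$. Terms of weight $\geq0$ vanish at the origin, so $W:=\n_\C(0)$ has dimension $r$. The exterior product of any $r+1$ elements of $\g$ vanishes on $J$ near $o$, hence identically. Using $\Lambda$, we see that all the orbits of $N_\C$ have dimension $r$, and that every $\xi\in\g_w$ is tangent to them.

If $\xi\in\g_0$, this tangency shows that $d\xi(0)$ has its image in $W$. So $H^\circ$ acts trivially on $\C^k/W$. An element of $H^\circ$ which commutes with $N$ also acts trivially on $W$. Its derivative is then unipotent and lies in a compact group, so this element is the identity. Thus $H^\circ$ acts faithfully on $N$.

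Suppose now that $\g\neq\s$, and let $w>0$ be minimal such that $\g_w\neq0$. We first show that the ideal $\mathfrak{k}=[\g_w,\g_{-w}]$ of $\g_0$ is zero.

Let $\m$ be the Lie algebra generated by $\m_{-1}:=\g_{-w}$, and fix an $H^\circ$-invariant scalar product on $\m_{-1}$. For $\xi\in\g_w$, the map $\ad\xi$ sends $\m_{-1}$ to $\g_0$, which acts on $\m$ by elements of $\m_0$. By the Jacobi identity, it sends $\m_{-j}$ to $\m_{-j+1}$ for $j\geq2$, and the resulting map $\m\to\m\oplus\m_0$ satisfies the identity of Theorem~\ref{tm:morimoto}. So it vanishes. This means that $\mathfrak{k}$ centralizes $\g_{-w}$.

Let $\mathfrak{t}$ be a maximal abelian subalgebra of the compact Lie algebra $\mathfrak{k}$. The bracket $\g_w\otimes\g_{-w}\to\mathfrak{k}$ is onto and $\mathfrak{t}$-equivariant, and $\mathfrak{t}$ acts trivially on $\g_{-w}$. Hence $\mathfrak{t}$ is spanned by elements $[\xi,\eta]$, where $\xi\in\g_w$ and $\eta\in\g_{-w}$ both commute with $\mathfrak{t}$.

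Suppose that a non-zero character $\theta$ of $\mathfrak{t}$ occurs in $\n\otimes_{\mathbb{R}}\C$, and let $\n^\theta$ be its eigenspace. This space is stable under $\ad\eta$. It is also stable under $\ad\xi$: indeed $\theta$ does not occur in $\g_{-w}$, and $[\xi,\g_{-w'}]\subset\g_{w-w'}=0$ for $0<w'<w$. A commutator has trace zero on $\n^\theta$, so $\theta([\xi,\eta])=0$. This forces $\theta=0$, which is absurd. So $\mathfrak{t}$ centralizes $\n$. By faithfulness $\mathfrak{t}=0$, whence $\mathfrak{k}=0$.

Pick $\xi\in\g_w\setminus\{0\}$. We have just seen that $[\xi,\n]\subset\n$. Let us deduce that $\xi$ is complete. Fix $z\in\C^k$, and choose $\eta\in\n_\C$ such that $\xi'=\xi-\eta$ vanishes at $z$. Then $\ad\xi'$ is a derivation of $\n_\C$ which preserves the Lie algebra of the stabilizer of $z$. This stabilizer is connected, so $\ad\xi'$ integrates to a flow on the orbit $N_\C\cdot z$, fixing $z$. The generator of this flow has the same brackets with $\n_\C$ as $\xi'$, and the same value at $z$. So it equals $\xi'$ on the orbit.

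On this orbit, the finite dimensional Lie algebra $\n_\C+\C\xi'$ is therefore spanned by complete fields. By a theorem of Palais \cite{Palais}, all its elements are complete. Since $z$ is arbitrary, $\xi$ is complete on $\C^k$. Thus $\xi\in\s$, which contradicts Proposition~\ref{prop:graded}.
\end{proof}

\subsection{Extension of local symmetries}

\begin{proposition}\label{prop:extension}
Let $o$ be regular, and let $(\sigma_j)$ be symmetries converging to the identity on a fixed neighborhood of $o$. For $j$ large we have $\sigma_j=\exp\xi_j$, with $\xi_j\in\g$ and $\xi_j\to0$.
\end{proposition}

\begin{proof}
We first prove that $\sigma_j(0)\in N\cdot0$ for $j$ large. The action of $N$ is free and proper, so $Q=N\backslash\C^k$ is a manifold. On it, $\Lambda^{-m}$ converges locally uniformly to the class $[0]$. Let $B$ be a compact neighborhood of $[0]$.

Suppose that $[\sigma_j(0)]\neq[0]$ for infinitely many $j$. For these $j$, let $m_j$ be the first integer such that $\Lambda^{m_j}[\sigma_j(0)]\notin B$. Then $m_j\to\infty$, and this point lies in $\Lambda(B)$. So there are $\nu_j\in N$ such that $\Lambda^{m_j}\nu_j\sigma_j(0)$ is bounded. In particular $\nu_j\sigma_j(0)\to0$, and hence $\nu_j\to\id$. Lemma~\ref{lm:proper} applies to the maps $\Lambda^{m_j}\nu_j\sigma_j\Lambda^{-m_j}$. It provides $\sigma\in S$ with $[\sigma(0)]\neq[0]$, contrary to Proposition~\ref{prop:graded}.

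Next, we prove that any germ of symmetry $\sigma$ fixing $0$ belongs to $H$. By Lemma~\ref{lm:proper}, the sequence $\Lambda^m\sigma\Lambda^{-m}$, $m\geq0$, is relatively compact, and its limit values lie in $H$. By (W1), $\sigma$ has no term of negative weight. Let $p$ be its part of weight $0$, which is a polynomial automorphism. The sequence $\Lambda^mp\Lambda^{-m}$ has the same limit values as $\Lambda^m\sigma\Lambda^{-m}$.

View $p$ as a linear operator on the polynomials of weighted degree $a_j$, for each $j$. Conjugation by $\Lambda$ is then a linear map with eigenvalues of modulus $1$. A bounded orbit of such a map is recurrent, so $p\in H$.

Thus $\sigma_+=p^{-1}\sigma$ is a symmetry, and $\sigma_+-\id$ has only terms of positive weight. Suppose that $\sigma_+\neq\id$. Let $\xi$ be the part of lowest weight $w>0$ of $\sigma_+-\id$, seen as a vector field. Put $\epsilon_m=\|\Lambda^m_*\xi\|$, which tends to $0$. By (W1),
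\[\Lambda^m\sigma_+\Lambda^{-m}=\id+\Lambda_*^m\xi+o(\epsilon_m)\]
locally uniformly. These maps preserve $\Theta$. Pairing with a test form and dividing by $\epsilon_m$, we see that any limit value of $\epsilon_m^{-1}\Lambda_*^m\xi$ preserves $\Theta$. It is a non-zero element of $\g_w$, which contradicts Proposition~\ref{prop:finite}. So $\sigma=p\in H$.

These two steps show that $\sigma_j\in S$ for $j$ large. By Lemma~\ref{lm:proper}, $\sigma_j\to\id$ in the Lie group $S$, and the result follows.
\end{proof}

\section{Continuous symmetries and semi-abelian varieties}

This section is devoted to the following statement.

\begin{theorem}\label{tm:positive}
If $T$ has rank $r>0$, there is a pair $(Y,A)$ which is a semi-abelian model of every endomorphism whose Green current is $T$.
\end{theorem}

Among the regular points, we choose $o$ such that $\dim\g(o)$ is maximal. We have $\n\neq0$, and $\g(o)=\s$ consists of fields defined on $\C^k$. By maximality, $\g(o')=\s$ for every repelling point $o'$ close to $o$. If $z\in J$ is close to $o$, any finite family of elements of $\g(z)$ is defined near such a point $o'$, so $\g(z)=\s$. Using $\Lambda$, we get
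\begin{equation}\label{eq:constant}
\g(z)=\s\quad\text{for all }z\in\tilde J.
\end{equation}
The algebra $\g_0$ acts faithfully and semisimply on $\n$, so $\n$ is the nilradical of $\s$. Its center $\z\neq0$ is therefore preserved by every automorphism of $\s$.

\subsection{Periods of the Poincar\'e map}

\begin{lemma}\label{lm:lattice}
The group $\Pi=\{\zeta\in\z:\Phi\circ\exp\zeta=\Phi\}$ is a lattice in $\z$.
\end{lemma}

\begin{proof}
The group $\Gamma=\{\sigma\in S^\circ:\Phi\sigma=\Phi\}$ is discrete, because $\Phi$ is injective near $0$. We claim that it is cocompact in $S^\circ$.

Let $(\sigma_j)$ be a sequence in $S^\circ$. By Lemma~\ref{lm:normal}, we may assume that $\Phi\sigma_j$ converges to a map $\Psi$ with $\Psi^*T=\Theta$. As $\Theta^k\neq0$, the Jacobian of $\Psi$ is not identically zero. So $\Psi$ is invertible near some regular point $o'$ close to $o$. Near $o'$, the maps $\Psi^{-1}\Phi\sigma_j$ are symmetries converging to the identity.

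By Proposition~\ref{prop:extension} applied at $o'$, and by \eqref{eq:constant}, we have $\Phi\sigma_j=\Psi\exp\xi_j$ with $\xi_j\in\s$ and $\xi_j\to0$. This holds near $o'$, hence on $\C^k$. So the coset $\Gamma\sigma_j\exp(-\xi_j)$ does not depend on $j$, and $\Gamma\sigma_j$ converges. This proves the claim.

By Propositions~\ref{prop:graded} and~\ref{prop:finite}, $S^\circ=N\rtimes H^\circ$, where $H^\circ$ is a compact group of automorphisms of $N$. We conclude with Theorem~\ref{tm:auslander}.
\end{proof}

A \emph{deck germ} is a germ of biholomorphism $\delta:(\C^k,z)\to(\C^k,z')$ such that $z,z'\in\tilde J$ and $\Phi\delta=\Phi$. It is a symmetry. By \eqref{eq:constant}, it induces an automorphism $\delta_*$ of $\s$, and hence of $\z$. For $\zeta\in\z$, analytic continuation in $t$ gives
\begin{equation}\label{eq:deck}
\Phi\circ\exp(t\,\delta_*\zeta)\circ\delta=\Phi\circ\exp(t\zeta)\quad\text{near }z,\text{ for all }t\in\C.
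\end{equation}
It follows that $\delta_*\Pi=\Pi$. Let $\mathcal{M}\subset\mathrm{GL}(\Pi)$ be the group generated by the maps $\delta_*$. Let $\fa\subset\z$ be the space of vectors whose $\mathcal{M}$-orbit is finite.

\begin{lemma}\label{lm:monodromy}
The space $\fa$ is non-zero, and $\mathcal{M}$ acts on it through a finite group.
\end{lemma}

\begin{proof}
Fix a cut-off function $\chi\geq0$ on $\C$ equal to $1$ near $0$. For $z\in\C^k$ and $\zeta\in\z$, we measure the area of the complex orbit of $\zeta$ through $z$ by
\[\mathcal{A}(z,\zeta)=\int_\C\chi(t)\,dd^c_t\,u(\exp(t\zeta)z).\]
This function is continuous, and $\mathcal{A}(\Lambda z,\Lambda_*\zeta)=d\,\mathcal{A}(z,\zeta)$.

If $\zeta\neq0$, then $\zeta(0)\neq0$, so $\mathcal{A}(0,\zeta)>0$ by Lemma~\ref{lm:normal}(2). Since $\Lambda_*$ expands $\z$, the scaling relation shows that $\mathcal{A}(z_m,\zeta_m)\to\infty$ whenever $z_m\to0$ and $\zeta_m\to\infty$. In particular, the linear maps preserving $\mathcal{A}(0,\cdot)$ form a compact group.

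Let $\delta$ be a deck germ from $z$ to $z'$. By \eqref{eq:deck}, $\mathcal{A}(z',\delta_*\zeta)=\mathcal{A}(z,\zeta)$. Hence
\[\mathcal{A}(\Lambda^{-m}z',\Lambda_*^{-m}\delta_*\Lambda_*^m\zeta)=\mathcal{A}(\Lambda^{-m}z,\zeta)\longrightarrow\mathcal{A}(0,\zeta).\]
So for $M=\delta_*$, the sequence $\Lambda_*^{-m}M\Lambda_*^m$ is bounded and its limit values preserve $\mathcal{A}(0,\cdot)$. This property is stable under products, and the inverse of a deck germ is a deck germ. So it holds for every $M\in\mathcal{M}$.

The eigenvalues of each $M\in\mathcal{M}$ thus have modulus $1$. As $M$ preserves a lattice, they are roots of unity. The congruence subgroup of level $3$ of $\mathcal{M}$ therefore consists of unipotent matrices. Its fixed space is non-zero by Kolchin's theorem. It equals $\fa$, because a unipotent matrix fixes every vector fixed by one of its powers.
\end{proof}

\subsection{Algebraic vector fields}
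Let $x_1,\ldots,x_k$ be affine coordinates on $\P^k$ which are regular at $o$. Through $\Phi$, we view $\C(x)=\C(\P^k)$ as a field of meromorphic functions on $\C^k$. A vector field $\zeta\in\z$ acts on meromorphic functions as a derivation. We say that it is \emph{algebraic} if the functions $\zeta x_j$ are algebraic over $\C(x)$.

\begin{proposition}\label{prop:algebraic}
An element of $\z$ is algebraic if and only if it belongs to $\fa$.
\end{proposition}

\begin{proof}
Given non-zero polynomials $P_j$, only finitely many $\zeta\in\z$ satisfy all the equations $P_j(x,\zeta x_j)=0$. Deck germs permute these solutions. So algebraic elements belong to $\fa$.

Conversely, let $U$ be a small neighborhood of $o$, and let $U_0\Subset U$ be given by (BD). If $\tau:U_0\to U_0$ is an inverse branch of $f^n$, then $\delta=\Lambda^n\tau$ defines a deck germ at each point of $U_0\cap J$. By Lemma~\ref{lm:monodromy}, there are $M\in\mathrm{GL}(\fa)$ and $\epsilon>0$ such that, for infinitely many $n$, at least $\epsilon d^{kn}$ of these branches satisfy $\delta_*^{-1}|_{\fa}=M$.

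Let $\zeta\in\fa$, and put $\psi_n=\Phi\circ\exp(M^{-1}\zeta)\circ\Lambda^n$. Then $\psi_n^*T=d^nT$ on $U$. By \eqref{eq:deck}, we have $\psi_n\circ\tau=\Phi\circ\exp\zeta$ for the above branches. By Lemma~\ref{lm:siu}, the graph of $\Phi\circ\exp\zeta$ over $U_0$ lies in a subvariety of dimension $k$ whose degree is bounded independently of $\zeta$.

Fix $\zeta\in\fa$ and $j$, and put $y_t=x_j\circ\exp(t\zeta)$. There is an integer $e$ such that, for every small real $t$, the monomials of degree $\leq e$ in $(x,y_t)$ are linearly dependent over $\C$. They depend holomorphically on $t$. Hence there is a non-zero polynomial $P_t$, with coefficients holomorphic in $t$ near $0$, such that $P_t(x,y_t)=0$. For a new variable $v$, write
\[P_t(x,x_j+tv)=t^lP(x,v)+O(t^{l+1}),\qquad P\neq0.\]
Substituting $v=(y_t-x_j)/t=\zeta x_j+O(t)$, we find $P(x,\zeta x_j)=0$.
\end{proof}

\subsection{Construction of the model}

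\begin{proof}[Proof of Theorem~\ref{tm:positive}]
Let $\mathcal{K}$ be the field generated over $\C(x)$ by the functions $\zeta x_j$, for $\zeta\in\fa$. It is a finite extension of $\C(x)$, on which the elements of $\fa$ act as commuting derivations. Let $\pi:Y\to\P^k$ be the normalization of $\P^k$ in $\mathcal{K}$, and put $L=\pi^*\mathcal{O}(1)$.

Let $g$ be an endomorphism with $T_g=T$. We first lift it to $Y$. The open set $\Phi(\C^k)$ is forward invariant under $f$ and meets $J$, so it has full measure. Since $\Phi=f^m\Phi\Lambda^{-m}$, the critical values of $\Phi$ lie in a countable union of hypersurfaces. As $g$ preserves $\mu$, there are thus points $z,z'\in\tilde J$ and a germ of biholomorphism $\gamma:(\C^k,z)\to(\C^k,z')$ such that $\Phi\gamma=g\Phi$.

This germ multiplies $\Theta$ by a constant. By \eqref{eq:constant}, it induces an automorphism $\gamma_*$ of $\z$, and
\[\big((\gamma_*\zeta)x_j\big)\circ\gamma=\zeta(x_j\circ g).\]
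If $\zeta\in\fa$, the right-hand side belongs to $\mathcal{K}$, so it is algebraic over $g^*\C(x)$. Hence $\gamma_*\zeta$ is algebraic, and $\gamma_*\fa=\fa$ by Proposition~\ref{prop:algebraic}. The same formula then shows that composition with $\gamma$ maps $\mathcal{K}$ into itself. As $Y$ is a normalization, we obtain a finite endomorphism $g_Y$ which lifts $g$, and
\begin{equation}\label{eq:intertwine}
\zeta(h\circ g_Y)=\big((\gamma_*\zeta)h\big)\circ g_Y\quad\text{for all }h\in\mathcal{K},\ \zeta\in\fa.
\end{equation}
In particular, $f$ has such a lift $f_Y$, and $f_Y^*L=dL$.

We now show that the derivations $\zeta\in\fa$ have no poles. For a prime divisor $E\subset Y$, let $m(E)\geq0$ be the largest order of pole along $E$ of the functions $\zeta h$, for $\zeta\in\fa$ and $h\in\mathcal{O}_{Y,E}$. Put $P=\sum m(E)E$. If $f_Y$ maps $E'$ onto $E$ with ramification index $e$, then \eqref{eq:intertwine} gives $e\,m(E)\leq m(E')$. In other words, $f_Y^*P\leq P$. On the other hand,
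\[L^{k-1}\cdot f_Y^*P=d\,L^{k-1}\cdot P.\]
So $P=0$. Since $Y$ is normal, $\fa$ is contained in the Lie algebra of the algebraic group $\Aut^\circ(Y)$.

Let $A$ be the Zariski closure of $\exp\fa$ in $\Aut^\circ(Y)$. It is connected, commutative and of positive dimension. For $g$ as above, consider the closed subgroup of $A\times A$ formed by the pairs $(a,a')$ with $g_Y\circ a=a'\circ g_Y$. By \eqref{eq:intertwine}, it projects onto both factors. The first projection is injective, because $g_Y$ is onto. So this subgroup is the graph of an isogeny, which gives \eqref{model} for $g$.

It remains to see that the maximal vector subgroup $A_u$ of $A$ is trivial. The isogeny attached to $f$ restricts to an automorphism of $A_u$. Let $e$ be the dimension of a general $A_u$-orbit. The map $f_Y$ sends a general orbit onto a general orbit. It does so by an affine map between affine spaces of dimension $e$, hence bijectively. By the projection formula, the degree of the closure of the orbit with respect to $L$ is multiplied by $d^e$. But general orbits have the same degree. So $e=0$, the group $A_u$ is trivial, and $A$ is semi-abelian.
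\end{proof}

\section{Rigidity when the symmetries are isolated}

\subsection{A finiteness statement}

\begin{proposition}\label{prop:discrete}
Assume that $T=T_f$ has rank $0$. Let $g$ be an endomorphism of degree at least $2$, let $V$ be a connected open set meeting $J$, and let $0<c_1<c_2$. There are only finitely many holomorphic maps $\psi:V\to\P^k$ such that $\psi^*T_g=cT$ for some $c\in[c_1,c_2]$.
\end{proposition}

\begin{proof}
These maps form a compact set by Lemma~\ref{lm:normal}. So it is enough to show that a convergent sequence $\psi_j\to\psi$ is eventually constant. As $\psi^*T_g^k\neq0$, the map $\psi$ is invertible near some repelling point $o$. On a neighborhood $U$ of $o$, the maps $\sigma_j=\psi^{-1}\psi_j$ converge to the identity, and each of them multiplies $T$ by a constant.

Let $o'\in U$ be a repelling point of period $q$, and let $\tau$ be the local inverse of $f^q$ at $o'$. It is regular, since $r=0$. The commutators $\tau\sigma_j\tau^{-1}\sigma_j^{-1}$ are symmetries converging to the identity near $o'$. By Propositions~\ref{prop:finite} and~\ref{prop:extension}, they are trivial for $j$ large. So for $j$ large, depending on $o'$, the map $\sigma_j$ commutes with $\tau$, and hence fixes $o'$.

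In particular, $\sigma_j$ eventually commutes with the normal form $\Lambda$ at $o$. By (W1), all its terms then have weight $0$, so it lies in a fixed finite dimensional space of polynomial maps. An element of this space which vanishes at all the repelling points of $U$ is zero. By finite dimensionality, the same is true for a suitable finite set of repelling points. Therefore $\sigma_j=\id$ for $j$ large.
\end{proof}

\subsection{Proofs of Theorems~\ref{tm:A}, \ref{tm:B} and~\ref{tm:C}, and examples}\label{sec:examples}
We denote by $d'$ the degree of $g$.

\begin{proof}[Proof of Theorem~\ref{tm:A}]
We have $T_f=T_g=T$. If $T$ has positive rank, we apply Theorem~\ref{tm:positive}. Assume that the rank is $0$.

Let $\tau$ be the local inverse of $f^q$ at a repelling point of period $q$. Let $V$ be a connected neighborhood of this point with $\tau(V)\subset V$. For each $j$, choose $b_j$ such that $1\leq d'^{\,b_j}d^{-qj}<d'$. By Proposition~\ref{prop:discrete}, we have $g^{b_j}\tau^j=g^{b_{j'}}\tau^{j'}$ for some $j<j'$. Composing on the right with $f^{qj'}$, we obtain
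\[g^b\circ f^n=g^{b+m},\qquad\text{where }b=b_j,\quad n=q(j'-j),\quad m=b_{j'}-b_j.\]
This holds on an open set, hence on $\P^k$. Comparing degrees gives $d^n=d'^{\,m}$, so $m\geq1$.

By induction, $g^b\circ f^{ln}=g^{b+lm}$ for all $l\geq1$. So $F=f^{ln}$ and $G=g^{lm}$ satisfy $G\circ F=G\circ G$ as soon as $lm\geq b$. The roles of $f$ and $g$ can be exchanged, and all the pairs $(n,m)$ with $d^n=d'^{\,m}$ are proportional. A common multiple thus satisfies both relations in \eqref{rel}.
\end{proof}

For the converse, note that $F\circ G=F\circ F$ implies $G^*T_f=(\deg G)\,T_f$, whence $T_f=T_g$.

\begin{proof}[Proof of Theorem~\ref{tm:B}]
Preperiodic points are algebraic, Zariski dense and of canonical height $0$. This gives (c)$\Rightarrow$(b)$\Rightarrow$(a).

Under (a), Yuan's theorem \cite{Yuan} says that the Galois orbits of the points $x_i$ equidistribute both toward $\mu_f$ and toward $\mu_g$. So $\mu_f=\mu_g$, and Theorem~\ref{tm:A} gives (d).

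Under (d), we have $F\circ G^j=F^{j+1}$ for all $j$. Since $F$ is finite, a point has a finite $G$-orbit if and only if it has a finite $F$-orbit. This is (c).

If $f$ and $g$ commute, the current $g^*T_f/d'$ has the properties which characterize $T_f$. So $T_f=T_g$. By Theorem~\ref{tm:A}, $G\circ F=F\circ G=F\circ F$. As $F$ is onto, $G=F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:C}]
By Theorem~\ref{tm:positive}, $T_f$ has rank $0$. Let $U_0\Subset V$ be given by (BD). For $n$ large, choose $b_n$ such that $c_n:=c\,d'^{\,b_n}d^{-n}$ lies in $[1,d')$, and put $\psi_n=g^{b_n}\circ\sigma$.

For every inverse branch $\tau:U_0\to U_0$ of $f^n$, we have $(\psi_n\tau)^*T_g=c_nT_f$. By Proposition~\ref{prop:discrete}, the maps $\psi_n\tau$ lie in a finite set which does not depend on $n$. So one of them, say $\psi$, satisfies the assumption of Lemma~\ref{lm:siu}.

Let $Z$ and $Z'$ be the Zariski closures of the graphs of $\sigma$ and $\psi$. Then $\dim Z'=k$. For infinitely many $n$, we have $(f^n\times g^{b_n})(Z)=Z'$, and $c_n$ takes the value determined by $\psi$. In particular $\dim Z=k$.

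Take two such integers $n<n'$, and put $\Xi=f^{n'-n}\times g^{b_{n'}-b_n}$. The two factors of $\Xi$ have the same degree, and $\Xi(Z')=Z'$. For $l$ large, $\Xi^l(Z)$ is the image of $Z'$ under a map $f^i\times g^j$, which commutes with $\Xi$. So $\Xi^l(Z)$ is invariant under $\Xi$.
\end{proof}

\begin{example}
Latt\`es maps, power maps and their equivariant finite quotients are of semi-abelian type, and $A$ has an open orbit in these cases.

Here is a pair for which the second case of Theorem~\ref{tm:A} is needed, and whose dynamics is arbitrary in $k-2$ directions. Take two commuting Latt\`es maps of $\P^1$ of the same degree $d$ without a common iterate. For instance, use those induced by multiplication by $5$ and by $3+4i$ on $\C/\mathbb{Z}[i]$. After rescaling one of them, their homogeneous lifts $P$ and $Q$ to $\C^2$ commute. Let $R$ be any homogeneous self-map of $\C^{k-1}$ of degree $d$ with $R^{-1}(0)=\{0\}$, and set
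\[f[x:y]=[P(x):R(y)],\qquad g[x:y]=[Q(x):R(y)].\]
These endomorphisms of $\P^k$ commute and have no common iterate, so \eqref{rel} fails. They have a common model, with $Y=\P^k$ and $A=\mathbb{G}_m$ acting by $t\cdot[x:y]=[tx:y]$.

Finally, the converse of Theorem~\ref{tm:positive} holds. Let $(Y,A)$ be a model of $f$, and let $K$ be the maximal compact subgroup of $A$. It is a real torus and $\alpha(K)=K$. As $K$ is connected and compact, we can write $a^*\pi^*T-\pi^*T=dd^c\varphi_a$ for $a\in K$, with $\varphi_a$ bounded uniformly in $a$. By \eqref{model},
\[a^*\pi^*T-\pi^*T=d^{-n}\,dd^c\big(\varphi_{\alpha^n(a)}\circ f_Y^n\big)\longrightarrow0.\]
So $K$ preserves $\pi^*T$, and $T$ has positive rank. Thus $f$ is of semi-abelian type exactly when its Green current has a continuous family of local symmetries near a point of $J_f$. In that case $J_f$ contains real analytic arcs. For instance, a map whose set $J_f$ is totally disconnected is never of semi-abelian type.
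\end{example}

\end{document}
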